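# Bulk universality for deformed Wigner matrices with finite or infinite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove fixed-energy bulk universality for $V+W$, where $V$ is an arbitrary Hermitian matrix of the same symmetry class as $W$, and the i.i.d. entries of $W$ have finite variance or, more generally, lie in the Gaussian domain of attraction. The result follows from a theorem on matrices with independent entries that makes no moment assumption. That theorem also covers all real Lévy matrices of index $\alpha\in(1,2)$, with arbitrary deformations.

## 1. Introduction

Let $(\beta,\mathbb F)$ be $(1,\mathbb R)$ or $(2,\mathbb C)$. Let $H=H_N$ be a random $N\times N$ Hermitian matrix over $\mathbb F$ with eigenvalues $\lambda_i$. Write $\langle X\rangle=N^{-1}\operatorname{Tr}X$ and $m_X(z)=\langle (X-z)^{-1}\rangle$.

We call $H$ *universal at $E_N$ with density $\rho_N$* if, for all $k$ and $O\in C_c(\mathbb R^k)$,
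$$
\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}O\big(N\rho_N(\lambda_{i_1}-E_N),\dots,N\rho_N(\lambda_{i_k}-E_N)\big)\longrightarrow\int O\,\varrho^{(\beta)}_k. \tag{1}
$$
Here $\varrho_k^{(\beta)}$ is the limiting bulk correlation function of the GOE or GUE at unit density.

### Previous results

Lee, Schnelli, Stetler and Yau [18] proved an energy-averaged form of (1) for $H=V+W$. They assume that $W$ has subexponential entries. Their $V$ is diagonal, and satisfies conditions that force the limiting density to be supported on one interval with square-root edges. The best later results that I know are the following.

* **Fixed energy.** Landon, Sosoe and Yau [17] removed the energy average. Bourgade and Huang [10] recently gave a new proof for Wigner matrices with all moments.
* **General deformations.** Erdős, Krüger and Schröder [13] allow non-diagonal $V$ of bounded norm, as well as variance profiles and correlations. Cipolloni, Erdős and Henheik [12] prove local laws for any polynomially bounded $V$. Both works assume moments of all orders.
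* **Few moments.** For $V=0$, Aggarwal [1] needs $2+\varepsilon$ moments. Johansson [15] treats finite variance, but only for complex matrices with a Gaussian component of order one.
* **Infinite variance.** For $V=0$, Aggarwal, Lopatto and Yau [2] treat symmetric entries that differ from an $\alpha$-stable variable by a variable of finite variance. For $1<\alpha<2$ they cover all energies, except $E=0$ when $\alpha$ lies in a countable exceptional set.

### New results

Let $W$ be Hermitian with independent entries $(w_{ij})_{i\le j}$. Assume that $w_{ii}\to0$ in probability, uniformly in $i$. For $i<j$ let $w_{ij}=\xi_{ij}/a_N$, where $\mathbb E\xi_{ij}=0$ and one of the following holds.

**(a)** We have $a_N=\sqrt N$ and $\mathbb E|\xi_{ij}|^2=1$, and the variables $|\xi_{ij}|^2$ are uniformly integrable in $i,j,N$. If $\beta=2$, also $\sup|\mathbb E\xi_{ij}^2|<1$.

**(b)** The $\xi_{ij}$ are copies of a fixed $\xi\not\equiv0$ for which $\ell(x)=\mathbb E|\xi|^2\mathbf 1_{|\xi|\le x}$ is slowly varying. The normalization satisfies $a_N\to\infty$ and $N\ell(a_N)/a_N^2\to1$. If $\beta=2$, then $\xi$ is not supported on a line.

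**Theorem 1.** *Let $V=V_N$ be any deterministic Hermitian matrix over $\mathbb F$. Let $\rho_{\rm fc}$ be the density whose Stieltjes transform solves $m_{\rm fc}(z)=m_V(z+m_{\rm fc}(z))$. If $\liminf\rho_{\rm fc}(E_N)>0$, then $V+W$ is universal at $E_N$ with density $\rho_{\rm fc}(E_N)$.*

*The same holds if $V$ is diagonal and independent of $W$, with i.i.d. entries of any fixed law. In that case $m_V$ is replaced by the Stieltjes transform of this law.*

This contains the two main theorems of [18]. To my knowledge, it is new even for $V=0$ and i.i.d. entries of finite variance. We deduce it from a more general statement.

**Definition.** Let $0<b\le1/10$ and $0<c\le1$. The matrix $H$ is *$(b,c)$-admissible* if its entries $(h_{ij})_{i\le j}$ are independent and the following holds. For all $i<j$ and $u\in[N^{-b},1]$, the law of $h_{ij}$ is a mixture $(1-p)\nu+p\nu'$ of probability measures with
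$$
p\le N^{-b},\qquad \operatorname{diam}\operatorname{supp}\nu\le u,\qquad \operatorname{Var}\nu\ge c\,u^{1-b}/N. \tag{2}
$$
For $\beta=2$, *condition (C)* means that at $u=N^{-b}$ the measures $\nu$ can be chosen so that their $2\times2$ covariance matrices have condition number at most $N^b$.

Nothing is assumed about $\nu'$ or the diagonal entries. Adding a deterministic matrix preserves admissibility. Define the smoothed mean density by
$$\rho_H(E)=\pi^{-1}\operatorname{Im}\mathbb E\,m_H(E+\mathrm iN^{-b/4}).$$

**Theorem 2.** *Let $H_N$ be $(b,c)$-admissible for all large $N$.*

1. *The functions $\rho_H$ are bounded and Hölder continuous, uniformly in $N$. If the mean spectral measures converge vaguely, the limit has a bounded Hölder continuous density, and $\rho_H$ converges to it locally uniformly.*
2. *Suppose $\liminf\rho_H(E_N)>0$. There is $r>0$ such that, for all $\varepsilon,D>0$ and large $N$, with probability at least $1-N^{-D}$, every unit eigenvector $\psi$ with eigenvalue in $[E_N-r,E_N+r]$ satisfies $\|\psi\|_\infty\le N^{-1/2+\varepsilon}$.*
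3. *Suppose $\liminf\rho_H(E_N)>0$, and assume (C) if $\beta=2$. Then $H$ is universal at $E_N$ with density $\rho_H(E_N)$.*

**Corollary 3.** *Let $\xi$ be real, with $\mathbb P(|\xi|>x)$ regularly varying of index $-\alpha$, where $1<\alpha<2$. Let $N\mathbb P(|\xi|>a_N)\to1$, and let $W$ be symmetric with i.i.d. entries distributed as $\xi/a_N$. Then Theorem 2 applies to $V+W$ for every deterministic real symmetric $V$.*

For $V=0$ the limiting spectral measure exists [4], and its density is positive at $0$ [8]. Thus Corollary 3 settles the energy left open in [2] for $\alpha>1$. It also removes the assumptions of symmetry and of closeness to a stable law.

**Scope.** Uniform integrability in (a) cannot be weakened to Lindeberg's condition. A randomly signed Erdős–Rényi graph of mean degree $\frac12\log N$ satisfies that condition, but its isolated vertices violate (1) at $E=0$. Theorem 2 does cover graphs of mean degree between $N^\varepsilon$ and $N/2$, with any deformation. It does not cover the polylogarithmic degrees of [14], or Lévy matrices with $\alpha\le1$.

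### Method and credit

At each spectral scale $\eta$ we write $H=A+Y$. Conditionally on $A$, the matrix $Y$ has an essentially flat variance profile, with row sums $\sigma$ slightly larger than $\eta$. This gives $m_H(z)\approx m_A(z+\sigma m_H(z))$. We never identify $m_A$, because this relation alone forces $m_H$ to be almost constant on the scale $\eta$. Summing over scales gives the local law.

Conditioning on large entries comes from [1, 2]. Our decomposition is in the spirit of Bernoulli decompositions [3]. The stability estimate localizes an inequality of Biane [6], and the use of small free convolutions is related to the method of characteristics [19]. The induction on scales is standard [5]. The last step is a Lindeberg version of the continuity argument in [11], followed by [17].

## 2. Conventions and quoted results

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec x$ if $|X|\le N^\varepsilon x$ w.o.p. for every $\varepsilon>0$. Such bounds are uniform in indices and spectral parameters, and over all matrices satisfying the hypotheses with given constants. By a net argument, they hold simultaneously on bounded regions in $\{\operatorname{Im}z\ge1/N\}$.

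For $z=E+\mathrm i\eta$ with $\eta>0$, put $G=(H-z)^{-1}$, $m=m_H$ and $M=\mathbb Em$. With $\psi_k$ the orthonormal eigenvectors, put
$$d_i(z)=|G|_{ii}=\sum_k\frac{|\psi_k(i)|^2}{|\lambda_k-z|}.$$
As $\eta$ increases, $d_i$ decreases and $\eta d_i$ increases. The spectral theorem gives
$$
|G_{ij}|\le\sqrt{d_id_j},\qquad \|Ge_i\|^2=\|G^*e_i\|^2=\operatorname{Im}G_{ii}/\eta\le d_i/\eta, \tag{3}
$$
$$
d_i(z)\le2+5\int_\eta^1\operatorname{Im}G_{ii}(E+\mathrm iy)\frac{dy}y\qquad(\eta\le1). \tag{4}
$$
For (4), an eigenvalue at distance $s\le1/2$ from $z$ is handled by integrating over $y\in[s,2s]$.

Every Stieltjes transform $f$ satisfies $\eta|f'|\le\operatorname{Im}f$, and $\eta\operatorname{Im}f$ increases with $\eta$. For Hermitian $\Delta$, interlacing and the resolvent identity give
$$
|m_{H+\Delta}-m_H|\le\min\Big\{\frac{C\operatorname{rank}\Delta}{N\eta},\ \frac{\langle\Delta^2\rangle^{1/2}}{\eta^2}\Big\}. \tag{5}
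$$
Likewise, deleting a row and the corresponding column changes $\operatorname{Tr}G$ by at most $C/\eta$. For independent entries, (5) and the bounded differences inequality, applied row by row, give
$$
\|m-M\|_{L^q}\le C_q/(\sqrt N\eta). \tag{6}
$$

We use three results from the literature.

**(A) Moment Efron–Stein inequality [9].** Let $Z$ be a function of independent variables, and let $Z_l$ be obtained by resampling the $l$-th variable. For $q\ge2$,
$$\|Z-\mathbb EZ\|_{L^q}\le C_q\Big\|\sum_l|Z-Z_l|^2\Big\|_{L^{q/2}}^{1/2}.$$

**(B) Talagrand's inequality, in the form of [16].** Let $X_j$ be independent centered vectors in a Euclidean space, with $\|X_j\|\le L$. Put $Z=\|\sum X_j\|$ and $v=\sup_{\|x\|=1}\sum\mathbb E(x\cdot X_j)^2$. Then $\operatorname{Var}Z\le v+2L\mathbb EZ$, and
$$\mathbb P(|Z-\mathbb EZ|\ge s)\le2\exp\Big(-\frac{s^2}{2v+4L\mathbb EZ+3Ls}\Big).$$

**(C′) Landon–Sosoe–Yau [17, Theorem 2.2].** Let $B$ be deterministic with $\|B\|\le N^C$. Suppose that $C^{-1}\le\operatorname{Im}m_B(x+\mathrm i\eta)\le C$ for $|x|\le L$ and $\eta_0\le\eta\le10$. Suppose that, for some $\delta>0$,
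$$N^{-1+\delta}\le\eta_0,\qquad L\le N^{-\delta},\qquad N^\delta\eta_0\le t\le N^{-\delta}L^2.$$
Let $U$ be a GOE or GUE matrix with off-diagonal variance $1/N$. Then $B+\sqrt tU$ is universal at $0$ with density $\pi^{-1}\operatorname{Im}m_t(\mathrm i0)$. Here $m_t(z)$ is the unique solution in $\mathbb C^+$ of $m_t=m_B(z+tm_t)$. The proof in [17] is written for $\beta=1$; as stated there, $\beta=2$ needs only notational changes.

## 3. Flat decomposition and approximate subordination

**Lemma 4.** *Let $H$ be $(b,c)$-admissible, $u\in[N^{-b},1]$ and $0<\sigma\le cu^{1-b}$. Then $H$ can be realized as $A+Y$ with the following properties. The matrix $A$ and numbers $\chi_{ij}=\chi_{ji}\in[0,1]$ are measurable with respect to a $\sigma$-field $\mathcal F$. Given $\mathcal F$, the entries $(y_{ij})_{i\le j}$ are independent, and*
$$
y_{ii}=0,\qquad \mathbb E_{\mathcal F}y_{ij}=0,\qquad |y_{ij}|\le u,\qquad \mathbb E_{\mathcal F}|y_{ij}|^2=\frac\sigma N(1-\chi_{ij}). \tag{7}
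$$
*Moreover, $\chi_*:=\max_iN^{-1}\sum_j\chi_{ij}\le3N^{-b}$ w.o.p.*

*Proof.* Take $\nu$ from (2). Variance is a concave function of a measure. Hence the probability measures on $\operatorname{supp}\nu$ with variance at least $\sigma/N$ form a compact, convex, metrizable set $\mathcal K$, which contains $\nu$.

Suppose $\tau\in\mathcal K$ has variance greater than $\sigma/N$. Choose a Borel set $J$ with $0<\tau(J)<1$. For small $s$, both measures $(1\pm s(\mathbf 1_J-\tau(J)))\tau$ lie in $\mathcal K$, so $\tau$ is not extreme. By Choquet's theorem, $\nu$ is therefore a mixture of measures on $\operatorname{supp}\nu$ with variance exactly $\sigma/N$.

Independently for each $i<j$, sample $\chi_{ij}\sim\mathrm{Bernoulli}(p)$. If $\chi_{ij}=0$, sample a component $\tau_{ij}$ of this mixture. If $\chi_{ij}=1$, let $\tau_{ij}$ be the point mass at a sample from $\nu'$. Put $\chi_{ii}=1$ and $\tau_{ii}=\delta_{h_{ii}}$.

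Let $\mathcal F$ be generated by these data. Given $\mathcal F$, sample $h_{ij}\sim\tau_{ij}$ independently, and let $A_{ij}$ be the mean of $\tau_{ij}$. Then (7) holds, and Chernoff's inequality bounds $\chi_*$. ∎

Assume (7). Let $H^{ij}$ be obtained from $H$ by replacing $y_{ij}$ with a conditionally independent copy $y'_{ij}$. In a term indexed by $(i,j)$, write $\tilde d_a$ for the larger of the values of $d_a$ for $H$ and for $H^{ij}$.

**Lemma 5.** *Assume (7). Let $\zeta\in\mathbb C^+$ be $\mathcal F$-measurable, and put $R=(A-z-\sigma\zeta)^{-1}$ and $r_i=\|Re_i\|$. Then*
$$|\mathbb E_{\mathcal F}m(z)-m_A(z+\sigma\zeta)|\le C\,\mathbb E_{\mathcal F}(T_1+T_2+T_3+T_4),$$
*where*
$$T_1=\sigma|m-\zeta||\langle GR\rangle|,\qquad T_2=\frac\sigma{N^2}\sum_{i,j}\chi_{ij}|G_{jj}||(GR)_{ii}|,$$
$$T_3=\frac\sigma{N^2}\sum_{i,j}|G_{ij}||(GR)_{ij}|,\qquad T_4=\frac u{N\sqrt\eta}\sum_{i\ne j}|y_{ij}-y_{ij}'|^2\,\tilde d_j^{\,3/2}\tilde d_i\,r_i.$$
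*If, in addition, $H$ has independent entries and $u\le\eta$, then*
$$
|M(z)-\mathbb Em_A(z+\sigma M(z))|\le\frac{C\sigma}{\eta^3}(N^{-1/2}+\mathbb E\chi_*)+\frac{C\sigma u}{\eta^2}\mathbb E\langle|G|\rangle^2. \tag{8}
$$

*Proof.* The resolvent identity gives
$$\langle R\rangle-m=\langle YGR\rangle+\sigma\zeta\langle GR\rangle.$$
Fix $i<j$ and put $P=y_{ij}e_ie_j^*+\bar y_{ij}e_je_i^*$. Define $P'$ in the same way from $y'_{ij}$. Let $\Delta=P'-P$, and let $G'$ be the resolvent of $H^{ij}$. Then
$$G'=G-G\Delta G+G\Delta G\Delta G'.$$
Given $\mathcal F$, the pairs $(P,G)$ and $(P',G')$ have the same law. Also, $P'$ is centered and independent of $(P,G)$. Hence
$$
\mathbb E_{\mathcal F}\operatorname{Tr}PGR=-\mathbb E_{\mathcal F}\operatorname{Tr}P'GP'GR+\mathbb E_{\mathcal F}\operatorname{Tr}P'G\Delta G\Delta G'R. \tag{9}
$$
Averaging $\operatorname{Tr}P'GP'GR$ over $y'_{ij}$ gives
$$\frac\sigma N(1-\chi_{ij})\big(G_{jj}(GR)_{ii}+G_{ii}(GR)_{jj}\big)+O\Big(\frac\sigma N\big(|G_{ij}(GR)_{ij}|+|G_{ji}(GR)_{ji}|\big)\Big).$$
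After summing over $i<j$ and dividing by $N$, this becomes $\sigma m\langle GR\rangle+O(T_2+T_3)$.

The last trace in (9) has eight terms. Four have the form
$$y'_{ij}G_{ja}\Delta_{aa'}G_{a'l}\Delta_{ll'}(G'R)_{l'i},\qquad\{a,a'\}=\{l,l'\}=\{i,j\},$$
and the other four have $i$ and $j$ exchanged. By (3), the displayed term has modulus at most $u|y_{ij}-y'_{ij}|^2\eta^{-1/2}\tilde d_j^{\,3/2}\tilde d_ir_i$. This proves the first claim.

For (8), take $\zeta=M(z)$. We have $\|G\|,\|R\|\le1/\eta$. Using (6) for $T_1$ and Cauchy–Schwarz for $T_3$, we see that $T_1,T_2,T_3$ contribute the first term of (8).

For $T_4$, let $\hat G$ be the resolvent of $H-P$. Since $\|P\|,\|P'\|\le\eta$, the resolvent identity gives
$$\max(\|Gx\|,\|G'x\|)\le2\|\hat Gx\|\le4\|Gx\|\qquad\text{for all }x.$$
The square root is operator monotone, so $\tilde d_a\le2|\hat G|_{aa}\le4d_a$. Given $\mathcal F$, the matrix $\hat G$ is independent of $(y_{ij},y_{ij}')$. Therefore
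$$\mathbb E|y_{ij}-y'_{ij}|^2\tilde d_i\tilde d_j\le\frac{C\sigma}N\mathbb E\,d_id_j.$$
Together with $\tilde d_j^{\,1/2}r_i\le\eta^{-3/2}$, this gives the second term of (8). ∎

## 4. Subordination implies smoothness

The next lemma is deterministic. It assumes no regularity of $f$.

**Lemma 6.** *Let $g,f$ be Stieltjes transforms of probability measures. Let $z_0=E+\mathrm i\eta$, $\Lambda\ge100$ and $K\ge\sup_{y\ge\eta}\operatorname{Im}g(E+\mathrm iy)$. Put*
$$\sigma=\Lambda^5\eta/K,\qquad\mathcal E(z)=g(z)-f(z+\sigma g(z)),\qquad\mathcal D=\{|z-z_0|\le\eta/2\}\cup\{E+\mathrm i\Lambda^6\eta\}.$$
*If $|\mathcal E|\le\eta/\sigma$ on $\mathcal D$, then $\eta|g'(z_0)|\le3K/\Lambda$.*

*Proof.* Since $\eta|g'|\le\operatorname{Im}g$, we may assume $\operatorname{Im}g(z_0)\ge K/\Lambda$. Put $\omega=z_0+\sigma g(z_0)$. Then $y:=\operatorname{Im}\omega\ge\Lambda^4\eta$. If $\mu$ is the measure of $f$, then
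$$
I:=\sigma\int\frac{\mu(dx)}{|x-\omega|^2}=\frac{\sigma\operatorname{Im}f(\omega)}y=1-\frac{\eta+\sigma\operatorname{Im}\mathcal E(z_0)}y\in[1-2\Lambda^{-4},1].
$$

Put $r=\Lambda^6\eta$, $z_1=E+\mathrm ir$ and $\omega_1=z_1+\sigma g(z_1)$. Integrating $|g'(E+\mathrm is)|\le K/s$ gives
$$\sigma|g(z_1)-g(z_0)|\le6\Lambda^5\eta\log\Lambda\le r.$$
Thus $|\omega_1-\omega|\le2r$, and $|x-\omega_1|\le3|x-\omega|$ whenever $|x-\omega|\ge r$. Since $\operatorname{Im}f(\omega_1)\le2K$,
$$\sigma\int_{|x-\omega|\ge r}\frac{\mu(dx)}{|x-\omega|^2}\le\frac{9\sigma\operatorname{Im}f(\omega_1)}{\operatorname{Im}\omega_1}\le\frac{18}\Lambda.$$
The region $|x-\omega|<r$ therefore contributes at least $1/2$ to $I$. It follows that
$$\operatorname{Re}(1-\sigma f'(\omega))=1-I+2\sigma\int\frac{y^2\,\mu(dx)}{|x-\omega|^4}\ge\frac{y^2}{r^2}\ge\Lambda^{-4}.$$

Differentiating the definition of $\mathcal E$ gives
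$$(1-\sigma f'(\omega))\,g'(z_0)=f'(\omega)+\mathcal E'(z_0).$$
Here $|f'(\omega)|\le I/\sigma\le1/\sigma$, and Cauchy's estimate gives $|\mathcal E'(z_0)|\le2/\sigma$. Hence $|g'(z_0)|\le3\Lambda^4/\sigma$, as claimed. ∎

Every $z\in\mathcal D$ satisfies $\operatorname{Im}z\ge\eta/2$ and $d_i(z)\le2d_i(z_0)$. We use this in both applications of the lemma.

**Proposition 7.** *Let $H$ be $(b,c)$-admissible, and put $\theta=b^2/10$. There is $C=C(b,c)$ such that, on $\{\operatorname{Im}z\ge N^{-b/4}\}$,*
$$|M(z)|\le C,\qquad|M(z)-M(z')|\le C|z-z'|^\theta.$$

*Proof.* Fix $E$ and put $K(\eta)=1+\sup_{y\ge\eta}\operatorname{Im}M(E+\mathrm iy)$. Let $\eta_*=\eta_*(b,c)$ be small. For $N^{-b/4}\le\eta\le\eta_*$, take
$$K=K(\eta),\qquad\Lambda=\eta^{-\theta},\qquad\sigma=\Lambda^5\eta/K,\qquad u=\eta^{1+b}.$$
Then $N^{-b}\le u\le\eta/2$ and $\sigma\le\eta^{1-b^2/2}\le cu^{1-b}$, so Lemma 4 applies.

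By (4) and (6), $\mathbb E\langle|G|\rangle^2\le CK^2\log^2\eta$ on $\mathcal D$. Take $g=M$ and $f=\mathbb Em_A$. On $\mathcal D$, estimate (8) gives
$$\frac\sigma\eta|\mathcal E|\le C\Lambda^{10}\Big(\frac{N^{-b}}{\eta^2}+\frac u\eta\log^2\eta\Big)\le C\eta^{-b^2}(\eta^2+\eta^b\log^2\eta)\le1.$$
Lemma 6 now yields $|M'(E+\mathrm i\eta)|\le3K(\eta)\eta^{\theta-1}$. Integrating this bound gives
$$K(\eta)\le K(\eta_*)+3\theta^{-1}\eta_*^\theta K(\eta).$$
For small $\eta_*$, we conclude that $K(\eta)\le2K(\eta_*)\le2+2/\eta_*$.

Thus $|M'(E+\mathrm i\eta)|\le C\eta^{\theta-1}$ for all $E$ and all $\eta\ge N^{-b/4}$, the range $\eta\ge\eta_*$ being trivial. With $s=|z-z'|$, integrate along the polygon through $z,z+\mathrm is,z'+\mathrm is,z'$ to get the Hölder bound. Boundedness follows from $|M(z+\mathrm i)|\le1$. ∎

This proves part 1 of Theorem 2. Indeed, under vague convergence $M$ converges to the Stieltjes transform of the limit. That transform inherits both bounds on all of $\mathbb C^+$, and Stieltjes inversion applies.

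## 5. The local law

Let $\mathcal B(b,c)$ be the class of pairs $(H,E)$ such that $H$ is $(b,c)$-admissible and $\rho_H(E)\ge c$. For such pairs, Proposition 7, the monotonicity of $\eta\operatorname{Im}M$, and (6) show that w.o.p.
$$
c'\le\operatorname{Im}m(E+\mathrm i\eta)\le C \tag{10}
$$
for $N^{-b/4}\le\eta\le10$. The positive constants $c',C$ depend only on $b,c$.

**Proposition 8.** *Uniformly on $\mathcal B(b,c)$, we have $d_i(E+\mathrm i/N)\prec1$. Moreover, let $0<\delta<1/2$ and $\varepsilon=\min(b,\delta)/1000$. Then w.o.p.*
$$
|m(E+\mathrm i\eta)-M(E+\mathrm iN^{-b/4})|\le N^{-\varepsilon/2} \tag{11}
$$
*for $N^{-1+\delta}\le\eta\le N^{-b/4}$. In particular, (10) extends to $\eta\ge N^{-1+\delta}$.*

*Proof.* In Steps 1 and 2, let $\eta_1\in[N^{-1+\delta},1]$.

**Step 1. If $d_i(E+\mathrm i\eta_1)\prec N^\varepsilon$ for all $i$, then (11) holds w.o.p. for $\eta_1\le\eta\le N^{-b/4}$.**

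Fix such an $\eta$ and put $z_0=E+\mathrm i\eta$. Apply Lemma 4 with
$$K=N^{2\varepsilon},\qquad\Lambda=N^{3\varepsilon},\qquad\sigma=\Lambda^5\eta/K=N^{13\varepsilon}\eta,\qquad u=N^{-b/8}.$$
This is allowed because $\sigma\le cu$ for large $N$.

Let $\Omega$ be the event that $\max_ad_a(z_0)\le K/4$ for $H$ and for all the matrices $H^{ij}$. These matrices have the same law, so $\Omega$ holds w.o.p. By Markov's inequality and Lemma 4, w.o.p.
$$\mathbb P(\Omega^c\mid\mathcal F)\le\mathbb P(\Omega^c)^{1/2},\qquad\chi_*\le3N^{-b}.$$
Condition on such a realization of $\mathcal F$. The quantities below are bounded by powers of $N$, so $\Omega^c$ contributes negligibly to their moments.

Put $g=\mathbb E_{\mathcal F}m$ and $f=m_A$. Then $\operatorname{Im}g\le K$ on $\mathcal D$ and on the vertical half-line above $z_0$. On $\Omega$, the resolvent identity and (3) give, for $z\in\mathcal D$,
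$$|m_H(z)-m_{H^{ij}}(z)|\le\frac{CK}{N\eta}|y_{ij}-y_{ij}'|.$$
The sum $\sum_{i<j}|y_{ij}-y'_{ij}|^2$ has independent bounded terms and mean at most $N\sigma$. Since $N\sigma\ge1$, its $L^q$ norms are at most $C_qN\sigma$. By (A),
$$
\|m(z)-g(z)\|_{L^q(\mathbb P(\cdot\mid\mathcal F))}\le C_q\frac{K\sqrt{N\sigma}}{N\eta}\le C_qN^{-100\varepsilon}. \tag{12}
$$

Now apply Lemma 5 at $z\in\mathcal D$ with $\zeta=g(z)$. Put $\omega=z+\sigma g(z)$ and
$$r_*^2=\frac1N\sum_ir_i^2=\frac{\operatorname{Im}f(\omega)}{\operatorname{Im}\omega}\le\frac{2(K+|\mathcal E(z)|)}\eta.$$
On $\Omega$, (3) gives $|(GR)_{ij}|\le\sqrt{K/\eta}\,r_j$ and $N^{-1}\sum_i|G_{ij}|\le\sqrt{K/(N\eta)}$. Estimating $T_1,\dots,T_4$ in turn, we obtain
$$
\begin{aligned}
|\mathcal E|&\le\frac{C\sigma K^{5/2}r_*}{\sqrt\eta}\Big(N^{-100\varepsilon}+\chi_*+(N\eta)^{-1/2}+u\Big)+N^{-1}\\
&\le CN^{-82\varepsilon}(K+|\mathcal E|)^{1/2}+N^{-1}.
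\end{aligned}
$$
Thus $|\mathcal E|\le N^{-80\varepsilon}\le\eta/\sigma$, and Lemma 6 gives $\eta|g'(z_0)|\le3N^{-\varepsilon}$.

By Cauchy's formula, the bound (12) also holds for $\eta(m'-g')(z_0)$. Hence, unconditionally, $\eta|m'(E+\mathrm i\eta)|\le4N^{-\varepsilon}$ w.o.p. This statement concerns $H$ alone. We may therefore use a net in $\eta$ and integrate down from $N^{-b/4}$, where (6) applies. This proves (11).

**Step 2. Improving the entrywise bound.** Let $H^{(i)}$ be $H$ with row and column $i$ removed. Suppose that (10) holds w.o.p. for $\eta_1\le\eta\le1$. Suppose also that all the minors $H^{(i)}$ satisfy $\max_jd_j(E+\mathrm i\eta_1)\prec N^\kappa$, for some fixed $0<\kappa\le\varepsilon$. We claim that $H$ satisfies
$$
d_i(E+\mathrm i\eta_1)\prec N^{(1-b)\kappa}. \tag{13}
$$

Fix $\eta\in[\eta_1,1]$, and apply Lemma 4 with $u=N^{-\kappa}$ and $\sigma=cu^{1-b}$. Write column $i$ of $H=A+Y$, without its diagonal entry, as $a+y$. Put $Q=\operatorname{Im}(H^{(i)}-z)^{-1}$. Let $\Pi$ be the orthogonal projection onto $(Q^{1/2}a)^\perp$, and put $q_j=\Pi Q^{1/2}e_j$. Schur's formula gives
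$$|G_{ii}|^{-1}\ge\|Q^{1/2}(a+y)\|^2\ge Z^2,\qquad Z:=\Big\|\sum_{j\ne i}y_jq_j\Big\|.$$

Condition on $\mathcal F$ and $H^{(i)}$. W.o.p. these data satisfy
$$\max_jQ_{jj}\le\Gamma:=N^{\kappa(1+b/2)},\qquad\operatorname{Tr}Q\ge c'N/2,\qquad\chi_*\le3N^{-b}.$$
Also $\|Q\|\le1/\eta$ and $\|q_j\|^2\le Q_{jj}$. For such data,
$$\varsigma^2:=\mathbb EZ^2\ge\frac\sigma N\big(\operatorname{Tr}Q-\|Q\|-N\chi_*\Gamma\big)\ge c'\sigma/4.$$
In (B) we may take
$$L^2=u^2\Gamma\le CN^{-b\kappa/2}\varsigma^2,\qquad v\le\frac\sigma{N\eta}\le CN^{-\delta}\varsigma^2.$$
The variance bound in (B) gives $\mathbb EZ=(1-o(1))\varsigma$. The tail bound then gives $Z\ge\varsigma/2$ w.o.p. Hence $|G_{ii}|\le C/\sigma$ w.o.p., and (4) proves (13).

**Step 3. Induction.** Let $\mathsf P(a,\kappa)$ be the statement that, for every $c$,
$$d_i(E+\mathrm iN^{-a})\prec N^\kappa\quad\text{uniformly on }\mathcal B(b,c).$$
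The statement $\mathsf P(0,0)$ is trivial. Assume $\mathsf P(a,0)$, and put $a'=\min(a+\varepsilon,1-\delta)$. Monotonicity of $\eta d_i$ gives $\mathsf P(a',\varepsilon)$. By Step 1, (10) holds down to $\eta=N^{-a'}$.

If $(H,E)\in\mathcal B(b,c)$, then $(H^{(i)},E)\in\mathcal B(b,c/2)$ for large $N$, by interlacing and Proposition 7. Replacing $(N-1)^{-a'}$ by $N^{-a'}$ changes $d_j$ by at most a factor of $2$. Step 2 therefore shows that $\mathsf P(a',\kappa)$ implies $\mathsf P(a',(1-b)\kappa)$ for $0<\kappa\le\varepsilon$. Finitely many iterations reach any prescribed positive exponent, so $\mathsf P(a',0)$ holds.

After finitely many increases of $a$ we reach $\mathsf P(1-\delta,0)$. Step 1 then gives (11). Monotonicity gives $d_i(E+\mathrm i/N)\prec N^\delta$, and $\delta$ is arbitrary. ∎

Part 2 of Theorem 2 follows. By part 1, $\rho_H$ is bounded below on an interval of fixed length around $E_N$. On that interval, combine Proposition 8 with $|\psi_k(i)|^2\le d_i(\lambda_k+\mathrm i/N)/N$.

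## 6. Universality

We now prove part 3 of Theorem 2. After shifting $H$ and decreasing $c$, we may assume that $E_N=0$ and $(H,0)\in\mathcal B(b,c)$. Put $\mathfrak m=M(\mathrm iN^{-b/4})$ and $\rho=\pi^{-1}\operatorname{Im}\mathfrak m$. For $f_1,\dots,f_k\in C_c^\infty(\mathbb R)$, define
$$F(X)=\prod_{l=1}^k\operatorname{Tr}f_l(N\rho X).$$
It suffices to show that $\mathbb EF(H)$ converges to the corresponding GOE or GUE limit. Indeed, inclusion–exclusion over coinciding indices then gives (1) for $O=f_1\otimes\dots\otimes f_k$. General $O$ follows by uniform approximation, since the correlation measures are positive.

**Lemma 9.** *The derivatives of $F$ of order at most three in one matrix entry are bounded by $CN^{k+3}$. Suppose that $X$ satisfies $\max_ad_a(\mathrm i/N)\le\Gamma$, where $1\le\Gamma\le N^b/4$. Then these derivatives are bounded by $C\Gamma^{k+3}$ at every $X'$ obtained from $X$ by changing that entry, and its conjugate, by at most $N^{-b}$.*

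*Proof.* Let $z_0=\mathrm i/N$, and let $G$ now denote the resolvent of $X'$. By (3) and the resolvent identity, the entries of $G(z_0)$ are at most $2\Gamma$ in modulus. Let $z=w/(N\rho)$, with $w$ nonreal and bounded. We have
$$G(z)=G(z_0)+(z-z_0)G(z_0)\big(1+(z-z_0)G(z)\big)G(z_0).$$
By (3), the entries of $G(z)$ are therefore at most $C\Gamma/|\operatorname{Im}w|$ in modulus. Hence an $n$-th derivative of $m_{X'}(z)$ in the entry is bounded by $C(\Gamma/|\operatorname{Im}w|)^{n+1}$.

The Helffer–Sjöstrand formula reads
$$
\operatorname{Tr}f(N\rho X')=\frac1{\pi\rho}\int\bar\partial\tilde f(w)\,m_{X'}\Big(\frac w{N\rho}\Big)d^2w, \tag{14}
$$
where $\tilde f$ is a compactly supported extension of $f$ with $|\bar\partial\tilde f|\le C|\operatorname{Im}w|^4$. This proves the second bound. The first follows in the same way from $\|G(z_0)\|\le N$. ∎

**Lemma 10.** *Let $\Delta$ be Hermitian with $|\Delta_{ij}|\le N^{-3/4}$, and suppose that the pairs $(h_{ij},\Delta_{ij})_{i\le j}$ are independent. Then $(H+\Delta,0)\in\mathcal B(b/2,c/4)$ for large $N$. Moreover, $\mathbb Em_{H+\Delta}(\mathrm iN^{-b/8})=\mathfrak m+o(1)$, uniformly in $\Delta$.*

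*Proof.* For $u\ge N^{-b/2}$, use (2) at $u/2$. Adding $\Delta_{ij}$ increases the diameter of the component $\nu$ by at most $2N^{-3/4}$. It changes the standard deviation of this component by at most $N^{-3/4}$, which is $o((u^{1-b}/N)^{1/2})$. This gives admissibility. The last claim, and with it the lower bound on the density, follows from (5) and Proposition 7. ∎

### Adding a Gaussian component

Put $u=N^{-b}$ and $t=N^{-1+b/4}$, and identify $\mathbb F$ with $\mathbb R^\beta$. Use (2) at this $u$, with the choice given by (C) if $\beta=2$. Let $\chi_{ij}$ indicate that $h_{ij}$ was drawn from $\nu'$. Let $\mu_{ij}$ and $\Sigma_{ij}$ be the mean and covariance matrix of $\nu$. Define a Hermitian matrix $S$ with zero diagonal by
$$s_{ij}=-\frac t{2\beta N}(1-\chi_{ij})\,\Sigma_{ij}^{-1}(h_{ij}-\mu_{ij}),\qquad i<j.$$
Dropping indices, we have $\operatorname{tr}\Sigma\ge cN^{-1-b}$ and $\operatorname{tr}\Sigma\operatorname{tr}\Sigma^{-1}\le4N^b$. Thus
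$$
|s|\le CN^{-1+5b/4},\qquad\mathbb E|s|^2\le(t/N)^2\operatorname{tr}\Sigma^{-1}\le CN^{-3+5b/2}. \tag{15}
$$
Let $U=(g_{ij})$ be an independent GOE or GUE matrix. We claim that
$$
\mathbb EF(H+S+\sqrt tU)-\mathbb EF(H)\to0. \tag{16}
$$

Add the increments $s_{ij}+\sqrt tg_{ij}$ one at a time. W.o.p. all $\sqrt t|g_{ij}|$ are at most $N^{-3/4}/2$. Conditionally on such a $U$, Lemma 10 and Proposition 8 apply to each intermediate matrix. Hence $d_a(\mathrm i/N)\prec1$ for all these matrices.

Consider the step $(i,j)$ with $i<j$. Let $\phi(x)$ be the value of $F$ when this entry of the current matrix is set to $x$. The random function $\phi$ is independent of $(h,\chi,g)$. By Lemma 9, its derivatives up to order three are $\prec1$ uniformly on $|x-h|\le u$, and polynomially bounded everywhere.

Write $\tilde O$ for bounds that hold up to an arbitrarily small power of $N$. Taylor's formula and (15) give
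$$\mathbb E\phi(h+s+\sqrt tg)-\mathbb E\phi(h)=\mathbb E\nabla\phi(h)\cdot s+\frac t{2\beta N}\mathbb E\operatorname{tr}\nabla^2\phi(h)+\tilde O(N^{-3+4b}).$$
On $\{\chi=0\}$ we have $|h-\mu|\le u$. Expanding $\nabla\phi$ around $\mu$ and using independence gives
$$\mathbb E\nabla\phi(h)\cdot s=-\frac t{2\beta N}\mathbb E\big[(1-\chi)\operatorname{tr}\nabla^2\phi(\mu)\big]+\tilde O\Big(\frac tN\int|\Sigma^{-1}(x-\mu)|\,|x-\mu|^2\,\nu(dx)\Big).$$
The integral is at most $u(\operatorname{tr}\Sigma^{-1}\operatorname{tr}\Sigma)^{1/2}\le2N^{-b/2}$. Furthermore,
$$\mathbb E\big|\operatorname{tr}\nabla^2\phi(h)-(1-\chi)\operatorname{tr}\nabla^2\phi(\mu)\big|=\tilde O(u+p).$$
Each off-diagonal step therefore costs $\tilde O(tN^{-1-b/2}+N^{-3+4b})$. Each diagonal step costs $\tilde O(t/N)$, by a second-order expansion. The total is $\tilde O(N^{-b/4})$, which proves (16).

### Applying the Landon–Sosoe–Yau theorem

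Put $B=H+S$. By Lemma 10 and Propositions 7 and 8, the following hold w.o.p. for $|x|\le N^{-1/10}$:
$$
\begin{aligned}
c'\le\operatorname{Im}m_B(x+\mathrm i\eta)\le C&\qquad(N^{-1+b/8}\le\eta\le10),\\
m_B(x+\mathrm i\eta)=\mathfrak m+o(1)&\qquad(N^{-1+b/8}\le\eta\le N^{-1/10}).
\end{aligned} \tag{17}
$$
The $o(1)$ is uniform and deterministic. Since $|F|\le CN^k$, it suffices to show that $\mathbb E_UF(B+\sqrt tU)$ has the required limit for every deterministic sequence $B$ satisfying (17).

To obtain a norm bound, let $B^\flat$ be $B$ with its eigenvalues clipped to $[-N^{k+10},N^{k+10}]$. For nonreal $|z|\le20$, the resolvents $R,R^\flat$ of $B,B^\flat$ differ in norm by at most $4N^{-k-10}$. So $B^\flat$ also satisfies (17). The resolvents $G,G^\flat$ of $B+\sqrt tU$ and $B^\flat+\sqrt tU$ satisfy
$$G-G^\flat=(1-\sqrt t\,GU)(R-R^\flat)(1-\sqrt t\,UG^\flat).$$
By (14), replacing $B$ with $B^\flat$ changes $\mathbb E_UF$ by $o(1)$.

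Now (C′) applies to $B^\flat$, with $\eta_0=N^{-1+b/8}$ and $L=N^{-1/10}$. It remains to identify the density. For $0<\eta\le t$, (17) shows that the map $\zeta\mapsto m_{B^\flat}(\mathrm i\eta+t\zeta)$ sends the disc $|\zeta-\mathfrak m|\le\pi\rho/2$ into an $o(1)$-neighborhood of $\mathfrak m$. It therefore has a fixed point there, which equals $m_t(\mathrm i\eta)$ by uniqueness.

The density in (C′) is thus $\rho+o(1)$. A dilation by $1+o(1)$ does not affect (1). Together with (16), this completes the proof of Theorem 2. ∎

## 7. Proofs of Theorem 1 and Corollary 3

### Admissibility

Put $\alpha=2$ in cases (a) and (b), and choose $0<b\le1/10$ with $b<\alpha-1$. In (2), let $\nu$ be the law of $V_{ij}+w_{ij}$ conditioned on $|\xi_{ij}|\le x$, where $x=ua_N/2$. Its support has diameter at most $u$.

In all cases $a_N\ge c\sqrt N$ and $\mathbb E|\xi_{ij}|\le C$. Hence $x\to\infty$ uniformly in $u\in[N^{-b},1]$, and $p\le C/x\le N^{-b}$ for large $N$.

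In case (a), uniform integrability shows that the conditional covariance of $\xi_{ij}$ differs from its covariance by $o(1)$. This gives (2) and (C).

In case (b) and in Corollary 3, the truncated second moment $\ell$ is regularly varying of index $2-\alpha$, and $N\ell(a_N)/a_N^2$ has a positive limit. For Corollary 3 this is Karamata's theorem [7]. For large $x$, the conditional variance of $\xi$ is at least $\ell(x)/2$. Since $2-\alpha<1-b$, Potter's bound [7] gives
$$N\operatorname{Var}\nu\ge c\,\frac{\ell(ua_N/2)}{\ell(a_N)}\ge c'u^{1-b}.$$
This proves admissibility, and with it Corollary 3.

It remains to check (C) in the complex case (b). The smallest eigenvalue of the conditional covariance of $\xi$ is bounded below, because $\xi$ is not supported on a line. The largest is at most $2\ell(a_N)=N^{o(1)}$. So (C) holds.

### Identification of the density

Theorem 1 follows from Theorem 2 once we show that $\rho_H(E_N)-\rho_{\rm fc}(E_N)\to0$. First let $V$ be deterministic.

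Fix $\eta\ge2$ and $0<u<1$. Let $Y$ have zero diagonal, and let its off-diagonal entries be the centered versions of $w_{ij}\mathbf 1_{|w_{ij}|\le u/2}$. Uniformly in $i\ne j$,
$$
N\mathbb E|w_{ij}|\mathbf 1_{|w_{ij}|>u/2}\to0,\qquad N\mathbb E|y_{ij}|^2\to1. \tag{18}
$$
In case (a) this follows from uniform integrability. In case (b) it follows from slow variation and the bound
$$\mathbb E|\xi|\mathbf 1_{|\xi|>x}\le\sum_{n\ge0}\frac{\ell(2^{n+1}x)-\ell(2^nx)}{2^nx}=o(\ell(x)/x),$$
where the last step uses Potter's bound and dominated convergence.

By (18) and the assumption on the diagonal, $W-Y$ is the sum of a matrix of expected rank $o(N)$ and a matrix $\Delta$ with $\langle\Delta^2\rangle\le u^2$. The matrix $V+Y$ satisfies (7) with trivial $\mathcal F$, with $\sigma=\max N\mathbb E|y_{ij}|^2\to1$, and with $\chi_*\to0$. At $z=E_N+\mathrm i\eta$, estimates (5) and (8) therefore give
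$$\limsup_N|M(z)-m_V(z+M(z))|\le Cu.$$
Now let $u\downarrow0$. Since $\eta\ge2$, the map $\zeta\mapsto m_V(z+\zeta)$ is $\frac14$-Lipschitz on $\mathbb C^+$. Hence
$$
(M-m_{\rm fc})(E_N+\mathrm i\eta)\to0. \tag{19}
$$

For i.i.d. diagonal $V$, apply the same argument conditionally on $V$. By the Glivenko–Cantelli theorem, $m_V$ converges to the Stieltjes transform of the entry law, uniformly on $\operatorname{Im}z\ge2$. So (19) holds in this case too. In both cases, Vitali's theorem extends (19) to every fixed $\eta>0$.

Finally, we need Biane's uniform continuity estimate [6], whose proof is short. Let $\mu$ be the spectral measure of $V$, or the entry law in the random case. Put $\omega=z+m_{\rm fc}(z)$. Then
$$I:=\int\frac{\mu(dx)}{|x-\omega|^2}=\frac{\operatorname{Im}m_{\rm fc}}{\operatorname{Im}\omega}\le1.$$
By Cauchy–Schwarz,
$$\operatorname{Re}\Big(1-\int\frac{\mu(dx)}{(x-\omega)^2}\Big)\ge2(\operatorname{Im}\omega)^2I^2=2(\operatorname{Im}m_{\rm fc})^2.$$
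Differentiating the equation for $m_{\rm fc}$ now gives $|m_{\rm fc}'|\le\frac12(\operatorname{Im}m_{\rm fc})^{-2}$. Thus $(\operatorname{Im}m_{\rm fc})^3$ is Lipschitz on $\mathbb C^+$, uniformly in $V$.

Combining this with Proposition 7 and (19), we get
$$\limsup_N|\rho_H(E_N)-\rho_{\rm fc}(E_N)|\le C(\eta^\theta+\eta^{1/3})$$
for every $\eta>0$. Letting $\eta\downarrow0$ proves Theorem 1. ∎

## References

1. A. Aggarwal, *Bulk universality for generalized Wigner matrices with few moments*, Probab. Theory Related Fields 173 (2019).
2. A. Aggarwal, P. Lopatto, H.-T. Yau, *GOE statistics for Lévy matrices*, J. Eur. Math. Soc. 23 (2021).
3. M. Aizenman, F. Germinet, A. Klein, S. Warzel, *On Bernoulli decompositions for random variables, concentration bounds, and spectral localization*, Probab. Theory Related Fields 143 (2009).
4. G. Ben Arous, A. Guionnet, *The spectrum of heavy tailed random matrices*, Comm. Math. Phys. 278 (2008).
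5. F. Benaych-Georges, A. Knowles, *Lectures on the local semicircle law for Wigner matrices*, arXiv:1601.04055.
6. P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).
7. N. Bingham, C. Goldie, J. Teugels, *Regular Variation*, Cambridge University Press, 1987.
8. C. Bordenave, P. Caputo, D. Chafaï, *Spectrum of large random reversible Markov chains: heavy-tailed weights on the complete graph*, Ann. Probab. 39 (2011).
9. S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).
10. P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
11. P. Bourgade, H.-T. Yau, *The eigenvector moment flow and local quantum unique ergodicity*, Comm. Math. Phys. 350 (2017).
12. G. Cipolloni, L. Erdős, J. Henheik, *On a Rosenzweig–Porter-type model*, arXiv:2607.02446.
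13. L. Erdős, T. Krüger, D. Schröder, *Random matrices with slow correlation decay*, Forum Math. Sigma 7 (2019).
14. J. Henheik, A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566.
15. K. Johansson, *Universality for certain Hermitian Wigner matrices under weak moment conditions*, Ann. Inst. Henri Poincaré Probab. Stat. 48 (2012).
16. T. Klein, E. Rio, *Concentration around the mean for maxima of empirical processes*, Ann. Probab. 33 (2005).
17. B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).
18. J. O. Lee, K. Schnelli, B. Stetler, H.-T. Yau, *Bulk universality for deformed Wigner matrices*, Ann. Probab. 44 (2016), 2349–2425.
19. P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
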